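\documentclass[10pt,a4paper]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Inn}{Inn}

\begin{document}

\title[The Hom-conjecture over large algebraic extensions]{Grothendieck's Hom-conjecture for affine curves over large algebraic extensions of number fields}
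\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the subfield of $\Qb$ fixed by one automorphism $\sigma$. For almost all $\sigma$, we prove the Hom-version of Grothendieck's anabelian conjecture for affine hyperbolic curves over $K$: every open homomorphism over the absolute Galois group of $K$, from the fundamental group of a smooth variety to that of such a curve, comes from a unique dominant morphism. These fields are pseudo algebraically closed and have procyclic absolute Galois group. The same result follows for the fixed fields of finitely many automorphisms. The proof recovers archimedean height pairings of cusps from Kummer theory over $K$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns anabelian geometry over subfields of $\Qb$ that are fixed by finitely many automorphisms. In 1983, Grothendieck conjectured that the dominant morphisms to a hyperbolic curve over a number field can be read off from arithmetic fundamental groups. For isomorphisms of affine curves, this was studied by Nakamura~\cite{Nak} in genus zero and proved by Tamagawa~\cite{Tam}. Mochizuki~\cite{Moc99} proved it for all dominant morphisms (the \emph{Hom-version}) over sub-$p$-adic fields. He later proposed the wider class of Kummer-faithful fields as ground fields for the theory. We fix the terminology first.

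\begin{definition}
\begin{enumerate}[(i)]
\item (\cite[Definition~1.5]{Moc15}) A field $k$ of characteristic zero is \emph{Kummer-faithful} if $\bigcap_n nA(L)=0$ whenever $A$ is a semiabelian variety over a finite extension $L$ of $k$.
\item For a smooth geometrically connected variety $X$ over $k$, we write
\[ 1\to\Delta_X\to\Pi_X\to G_k\to 1 \]
for the exact sequence of \'etale fundamental groups. The set of open continuous homomorphisms $\Pi_X\to\Pi_Y$ over $G_k$ is denoted by $\Hom^{\rm open}_{G_k}(\Pi_X,\Pi_Y)$, and the set of dominant $k$-morphisms by $\Hom_k^{\rm dom}(X,Y)$.
\end{enumerate}
\end{definition}

Let $k$ be a number field, and let $\Qb(\sigma)$ be the fixed field of $\sigma\in G_k^e$. The words \emph{almost all} refer to the Haar measure. Asayama and Taguchi~\cite{AT} studied Mordell--Weil groups over these fields in search of new ground fields for anabelian geometry. The following is known:
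\begin{itemize}
\item for almost all $\sigma$, the field $\Qb(\sigma)$ is not sub-$p$-adic~\cite[Proposition~5.1]{AT}, but it is Kummer-faithful~\cite{Asa};
\item over Kummer-faithful fields, Hoshi~\cite{Hos} proved the conjecture for isomorphisms of affine curves under additional hypotheses, among them that the decomposition groups of closed points are preserved;
\item over a related class of fields, Hoshi, Mochizuki, and Tsujimura~\cite{HMT} obtained results for configuration spaces of curves of genus zero.
\end{itemize}
We show that these fields support the Hom-version itself, with no hypothesis on decomposition groups, already for $e=1$.

\begin{theorem}[$=$ Theorem~\ref{main}]\label{intro-main}
Let $k$ be a number field. For almost all $\sigma\in G_k$, the field $K=\Qb(\sigma)$ has the following property. For every smooth geometrically connected variety $X$ over $K$ and every affine hyperbolic curve $Y$ over $K$, the natural map
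\[ \Hom^{\rm dom}_K(X,Y)\longrightarrow \Hom^{\rm open}_{G_K}(\Pi_X,\Pi_Y)/\Inn(\Pi_Y) \]
is bijective.
\end{theorem}

Here $G_K\cong\Zh$ is abelian, so all of $\Pi_Y$ acts by conjugation on the homomorphisms over $G_K$. The theorem says that an open outer homomorphism $\Delta_X\to\Delta_Y$ which commutes with the \emph{single} automorphism $\sigma$ has the form $\sigma^n\circ f_*$, with $n\in\Zh$ and $f$ a morphism. For several automorphisms, the factor $\sigma^n$ disappears.

\begin{corollary}[$=$ Corollary~\ref{several}]\label{intro-cor}
For $e\ge2$ and almost all $\sigma\in G_k^e$, the same statement holds over $\Qb(\sigma)$ with $\Inn(\Delta_Y)$ in place of $\Inn(\Pi_Y)$.
\end{corollary}

The field $K$ in Theorem~\ref{intro-main} is pseudo algebraically closed. Its completions are algebraically closed, so there is no local Galois action to which $p$-adic Hodge theory could be applied. Sections of $\Pi_Y\to G_K$ do not characterize rational points either, since $G_K$ is free. We use archimedean geometry instead, in three steps.

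First, a homomorphism $\alpha\colon\Pi_X\to\Pi_Y$ gives linear relations modulo infinitely many primes among Kummer symbols of cusps. Since $\sigma$ is random, these force linear relations among archimedean height pairings. Second, on abelian covers the pairings are given by twisted Green's functions, whose poles determine the integral homology and its Hodge norm. This shows that $\alpha$ is algebraic on the Jacobians of all covers, with a uniform bound. Third, the bound and Kummer-faithfulness imply that $\alpha$ respects topological fundamental groups at every complex place. Its Galois orbit is then finite, and Mochizuki's theorem over a number field applies.

\begin{remark}
The use of Kummer classes of cusps goes back to Nakamura~\cite{Nak}. Our measure estimates follow the pattern of Zywina~\cite{Zyw} and Asayama~\cite{Asa}, and a computation like~\eqref{shift} appears in the latter paper. Our method needs a cusp on $Y$, so we prove nothing for proper targets. We also do not treat transcendental ground fields, and we obtain no explicit $\sigma$.
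\end{remark}

The plan is as follows. Section~\ref{sec-known} lists the results that we quote. Sections~\ref{sec-torsion} and~\ref{sec-kummer} contain the probabilistic arguments, and Section~\ref{sec-riemann} the analytic ones. Section~\ref{sec-jac} proves algebraicity on Jacobians, and Section~\ref{sec-proof} finishes the proof.

\section{Known results}\label{sec-known}

As $G_k$ is open in $G=G_\Q$, we may take $k=\Q$. We regard $\Qb$ as a subfield of $\CC$. For $\sigma\in G$, put $K=\Qb(\sigma)$ and $K_m=\Qb(\sigma^m)$. Let $\eps\colon G\to\Zh^\times$ be the cyclotomic character. The letter $\ell$ always denotes a prime.

For an abelian variety $A$ over $\Qb$ and $g\in G$, let $gA$ be the conjugate variety. Put $TA=\varprojlim A[n]$ and
\[ H_g(A)=g^{-1}H_1((gA)(\CC),\Z)\subset TA. \]
If $A$ is defined over $F$ and $h\in G_F$, then $H_{gh}(A)=h^{-1}H_g(A)$. If $A$ is the Jacobian of $C$, then $\Hom(H_g(A),\R)$ is the space of real harmonic $1$-forms on $(gC)(\CC)$. It carries the $L^2$-norm, called the Hodge norm.

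\begin{theorem}\label{known1}
The following statements hold for almost all $\sigma\in G$, every $m\ge1$, and every abelian variety $A\neq0$ over $K_m$.
\begin{enumerate}[\rm(1)]
\item \textup{(Jarden~\cite[Theorem~8.1]{Jar})} We have $[K(\mu_\ell):K]=m$ for infinitely many $\ell$.
\item \textup{(Jacobson--Jarden~\cite{JJ})} The group $A(K_m)[\ell^\infty]$ is finite for every $\ell$.
\item \textup{(Zywina~\cite{Zyw})} We have $A(K_m)[\ell]\ne0$ for infinitely many $\ell$.
\item \textup{(Asayama~\cite{Asa}; see also Remark~\ref{KF})} We have $\bigcap_n nA(K_m)=0$.
\end{enumerate}
\end{theorem}

In (2)--(4), Weil restriction reduces to $m=1$. By (1), we have $G_K\cong\Zh$, and $\eps$ is injective on $G_K$.

\begin{theorem}\label{known2}
Let $A$ and $B$ be abelian varieties over a number field $F$. The following statements hold for all large $\ell$.
\begin{enumerate}[\rm(1)]
\item \textup{(Faltings, Zarhin; see~\cite{FW,Zar})} The $G_F$-module $A[\ell]$ is semisimple, and $\Hom_{G_F}(A[\ell],B[\ell])=\Hom_F(A,B)\otimes\F_\ell$.
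\item \textup{(Serre~\cite{Ser}; see~\cite{Win}, \cite[Section~3.1]{Zyw})} For a finite Galois extension $L/F$ independent of $\ell$, the image of $G_L$ in $\mathrm{GL}(A[\ell])$ is a subgroup of bounded index in $\mathbf H_\ell(\F_\ell)$. Here $\mathbf H_\ell$ is a connected reductive group containing the scalars. It is the product of the reduction of a fixed torus and a semisimple group generated by one-parameter groups $\exp(tN)$, so its degree is bounded.
\item \textup{(Ribet~\cite{Rib}, Bertrand~\cite[Theorem~1]{Ber})} Let $S=A\times\mathbb G_{\rm m}^s$, and let $P\in S(F)$ be a point whose multiples have connected Zariski closure $S_P$. The Kummer map $G_{F(S[\ell])}\to S[\ell]$ of $P$ has image $S_P[\ell]$.
\end{enumerate}
\end{theorem}

We use (2) through two consequences. The image of $G_L$ contains a subgroup of bounded index in $\F_\ell^\times$. Moreover, by B\'ezout's theorem, a polynomial of bounded degree in the matrix entries vanishes either on the whole image or on a proportion $O(1/\ell)$ of it.

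\begin{theorem}[Mochizuki {\cite[Theorem~A]{Moc99}}]\label{moch}
Let $F$ be a number field, $X$ a smooth geometrically connected variety over $F$, and $Y$ a hyperbolic curve over $F$. Then
\[ \Hom_F^{\rm dom}(X,Y)\to\Hom^{\rm open}_{G_F}(\Pi_X,\Pi_Y)/\Inn(\Delta_Y) \]
is bijective.
\end{theorem}

We also use three standard facts on a hyperbolic curve $Y$. Open subgroups of $\Delta_Y$ have trivial centralizer in $\Delta_Y$. Distinct cuspidal inertia groups meet trivially. A dominant morphism to $Y$ over $\Qb$ is determined by its outer homomorphism of geometric fundamental groups.

\section{Torsion points over $\Qb(\sigma)$}\label{sec-torsion}

Each assertion about almost all $\sigma$ below involves countably many data defined over number fields. We may therefore fix these data and let $\sigma$ vary in a coset of an open subgroup. Events of measure $O(\ell^{-2})$ occur for only finitely many $\ell$ almost surely, by the Borel--Cantelli lemma.

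\begin{definition}
Let $m$ be even. An abelian variety $A$ over $K_m$ is \emph{$m$-regular} if the operator $\Phi_m=\sigma^m+\eps(\sigma)^{m/2}$ is invertible on $V_\ell A$ for at least one $\ell$.
\end{definition}

\begin{lemma}\label{regular}
\begin{enumerate}[\rm(1)]
\item An abelian variety over $K_d$ is $m$-regular for all sufficiently divisible $m$.
\item Let $C'\to C$ be an \'etale cover of smooth proper geometrically connected curves over $K_m$, Galois over $K_m$ with group an $\ell$-group. If $\Phi_m$ is invertible on $J_C[\ell]$, then $J_{C'}$ is $m$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\lambda$ be an eigenvalue of $\sigma^d$ on $V_2A$. For sufficiently divisible $m$, the number $(\lambda^2\eps(\sigma)^{-d})^{m/2d}$ is either $1$ or not a root of unity. In particular it is not $-1$.

(2) The direct image of $\F_\ell$ on $C$ is a successive extension of constant sheaves. Hence each eigenvalue of $\sigma^m$ on $J_{C'}[\ell]$ occurs on $J_C[\ell]$.
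\end{proof}

\begin{proposition}\label{modl}
For almost all $\sigma$, the following holds. Let $A$ be $m$-regular, $B$ an abelian variety over $K$, and $m'\ge1$. Then $\Phi_m$ is invertible on $A[\ell]$ for all but finitely many of the primes $\ell$ such that $\sigma^{m'}$ has eigenvalue $1$ on $B[\ell]\oplus\mu_\ell$.
\end{proposition}

\begin{proof}
By Weil restriction, we may assume that $A\neq0$ and $B$ are defined over a number field $F\subset K$. Take $L$ for $A\times B$ as in Theorem~\ref{known2}(2). Let $\sigma$ vary in a coset of $G_L$ containing an element for which $A$ is $m$-regular. By Chebotarev's theorem, the coset contains a Frobenius element at which $\det\Phi_m$ is a nonzero integer. Thus, for large $\ell$, the function $\det(\Phi_m\mid A[\ell])$ is not identically zero on the coset.

A polarization expresses $\eps$ as a quadratic form in the matrix entries. So this determinant is a homogeneous polynomial of bounded degree, and its zero set has measure $O(1/\ell)$ and is stable under scalars. In each orbit of the scalars, boundedly many elements satisfy the eigenvalue condition. The two conditions together have measure $O(\ell^{-2})$.
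\end{proof}

Fix a countable dense subset $\mathcal D$ of $G$ containing $1$.

\begin{proposition}\label{indep}
For almost all $\sigma$, the following holds. Let $A$ be an abelian variety over $K$, $m\geq1$, and $g\in\mathcal D$. If $\gamma_0,\dots,\gamma_{m-1}\in H_g(A)$ are not all zero, then $\sum_n\sigma^{-n}\gamma_n$ is nonzero in $A[\ell]/(\sigma^m-1)$ for infinitely many $\ell$.
\end{proposition}

\begin{proof}
Let $A'=\mathrm{Res}_{K_m/K}A$. Then $H_g(A')=H_g(A)^m$, and $(x_n)\mapsto\sum\sigma^{-n}x_n$ identifies $A'[\ell]/(\sigma-1)$ with $A[\ell]/(\sigma^m-1)$. So we may take $m=1$ and consider one vector $\gamma\neq0$. Passing to a quotient, we may assume that $A$ is $K$-simple.

Choose a model over $F\subset K$ and take $L$ as in Theorem~\ref{known2}(2). Replace $F$ by $L\cap K$, so that $\sigma$ and $G_L$ generate $G_F$. Since $\End_F(A)\otimes\Q$ is a division algebra, the map $\End_F(A)\to H_g(A)$, $a\mapsto a\gamma$, is injective. It remains injective modulo large $\ell$. By Theorem~\ref{known2}(1), every submodule of $A[\ell]$ is the kernel of an element of $\End_F(A)\otimes\F_\ell$. Hence $\gamma$ generates the $G_F$-module $A[\ell]$.

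Put $U=(\sigma-1)A[\ell]$. Multiplication by scalars shows that the event $U\ne A[\ell]$ has measure $O(1/\ell)$. In this event $G_L\gamma\not\subset U$, because $U$ is $\sigma$-stable. Therefore $h^{-1}\gamma\in U$ for only a proportion $O(1/\ell)$ of the $h\in G_L$. Conjugating $\sigma$ by $h$ preserves the measure and replaces $U$ by $hU$. It follows that the event $\gamma\in U\ne A[\ell]$ has measure $O(\ell^{-2})$. Finally, $U\neq A[\ell]$ infinitely often by Theorem~\ref{known1}(3).
\end{proof}

\begin{remark}\label{KF}
The same count recovers Theorem~\ref{known1}(4). For a non-torsion point $P$ of a simple $A$, Theorem~\ref{known2}(3) shows that the event ``$U\ne A[\ell]$ and $P\in\ell A(K)$'' has measure $O(\ell^{-2})$. So divisible points are torsion, and they vanish by Theorem~\ref{known1}(2).
\end{remark}

\section{Kummer symbols and archimedean heights}\label{sec-kummer}

We start with Kummer theory for points of line bundles. Let $A\neq0$ be an abelian variety over a number field $F$. Let $b\in A(F)$ be a point whose multiples have connected Zariski closure $B$, and let $F_\ell$ be generated over $F$ by all $\ell$-division points of $b$. We take $\ell$ large.

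Let $\LL$ be a symmetric rigidified line bundle on $A$, and $p$ a nonzero $F$-point of its fibre at $b$. Using $[\ell]^*\LL\cong\LL^{\ell^2}$, the $\ell$-th power map defines an \'etale cover $(\LL^\ell)^\times\to\LL^\times$ over $[\ell]$. Its group is a central extension of $A[\ell]$ by $\mu_\ell$, whose commutator is the Weil pairing of $\LL$~\cite[\S23]{Mum}. This group is constant over $F(A[\ell])$, since the elements inverted by $[-1]$ map bijectively to $A[\ell]$. Each $h\in G_{F_\ell}$ therefore acts on the fibre over $p$ by a scalar $c(h;\LL,p)\in\mu_\ell$. This scalar is multiplicative in $h$ and in $(\LL,p)$.

For $g\in G$, let $\|p\|_g$ be the norm of $gp$ in the canonical metric of $g\LL$.

\begin{lemma}\label{kummer}
Given finitely many pairs $(\LL_i,p_i)_{i\in I}$, there is a direct summand $W$ of $\Z^I$ such that:
\begin{enumerate}[\rm(1)]
\item for large $\ell$, the image of $c=(c(\,\cdot\,;\LL_i,p_i))_i\colon G_{F_\ell}\to\mu_\ell^I$ contains $W\otimes\mu_\ell$;
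\item $(\log\|p_i\|_g)_i\in W\otimes\R$ for every $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in\Z^I$, put $(\LL_z,p_z)=\bigotimes(\LL_i,p_i)^{z_i}$. Let $Z_1$ be the group of $z$ for which $\LL_z|_B$ is trivial. For such $z$, the rigidified trivialization turns $p_z$ into a number $w(z)\in F^\times$, as in the construction of deficient points in~\cite{JR}. Let $Z_0=\ker w$, and let $W$ be its annihilator. We have $\|p_z\|_g=|gw(z)|$ for $z\in Z_1$, which gives (2).

For (1), it suffices to show that a vector $z$ annihilated by the image of $c$ lies in $Z_0+\ell\Z^I$. Apply $c$ to commutators in $G_{F(A[\ell])}$. By Theorem~\ref{known2}(3), the Weil pairing of $\LL_z$ is trivial on $B[\ell]$. Thus $c_1(\LL_z|_B)$ is divisible by $\ell$. A symmetric bundle with zero Chern class has trivial square, so $z\in Z_1+\ell\Z^I$ for large $\ell$.

We may now assume $z\in Z_1$. Computing $c$ at a division point in $B$ shows that $w(z)$ is an $\ell$-th power in $F_\ell$. Apply Theorem~\ref{known2}(3) to $b$ together with a basis of $w(Z_1)$ modulo torsion. For large $\ell$ it gives $w(z)\in w(Z_1)^\ell$, that is, $z\in Z_0+\ell Z_1$.
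\end{proof}

Let $C$ be a smooth proper geometrically connected curve over $K_m$. Let $D,D'$ be nonzero divisors of degree zero, with disjoint supports in $C(K_m)$. For $g\in G$, take a real function $u$ on $(gC)(\CC)$ that is harmonic outside $gD$ and has singularity $n\log|t|$ at a point of multiplicity $n$. The archimedean height pairing is
\[ \langle D,D'\rangle_g=u(gD'). \]

We call $\ell$ \emph{good} for $C$ if $[K(\mu_\ell):K]=m$ and $\sigma^m-1$ is invertible on $J_C[\ell]$. Then $[D]$ has a unique $K_m$-rational $\ell$-division point. So $D=\ell E+\operatorname{div}f$ over $K_m$, with $E$ disjoint from $D'$, and $f$ is unique up to constants and $\ell$-th powers. We define the Kummer symbol
\[ \kappa_\ell(D,D')=\sigma^m(a)/a\in\mu_\ell,\qquad a^\ell=f(D'). \]
From now on we write $\mu_\ell$ additively. Put $\zeta=e^{2\pi i/m}$.

\begin{proposition}\label{transfer}
For almost all $\sigma$, the following holds. Let $C_0,\dots,C_s$ be curves over $K_m$ with $m$-regular Jacobians. Let $(D_{\nu t},D'_{\nu t})$ be pairs of divisors on $C_\nu$ as above, where $t$ runs over a finite set $\mathcal T$. Put
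\[ \kappa_\nu=(\kappa_\ell(D_{\nu t},D'_{\nu t}))_t,\qquad
\eta_{\nu,g}=\Bigl(\sum_{n=0}^{m-1}\zeta^{-n}\langle D_{\nu t},D'_{\nu t}\rangle_{g\sigma^n}\Bigr)_t. \]
Suppose that $\kappa_0$ lies in the $\F_\ell$-span of $\kappa_1,\dots,\kappa_s$ for every $\ell$ that is good for all the curves. Then, for any $g_0,\dots,g_s\in G$, the vectors $\eta_{0,g_0},\dots,\eta_{0,g_s}$ are linearly dependent modulo the complex span of the $\eta_{\nu,g_k}$ with $\nu\ge1$.
\end{proposition}

\begin{proof}
If $[K(\mu_\ell):K]=m$, then $\eps(\sigma)^{m/2}\equiv-1\pmod\ell$. Theorem~\ref{known1}(1) and Proposition~\ref{modl} therefore give infinitely many good primes.

Choose models of the curves and points over a number field in $K_m$, and let $F$ be its Galois closure. We let $\sigma$ vary in a coset of $G_F$. Let $I$ be the set of triples $(\nu,t,n)$ with $0\le n<m$. Each triple gives the point $([\sigma^nD_{\nu t}],[\sigma^nD'_{\nu t}])$ on the square of a Jacobian. Let $b$ be the resulting point on the product $A$ of these squares. After multiplying all divisors by a fixed integer, the multiples of $b$ have connected closure.

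The fibre of the Poincar\'e bundle at $([D],[D'])$ is, with a suitable sign convention, the Deligne pairing of $\mathcal O(D)$ and $\mathcal O(D')$. It contains the element $p=\langle1_D,1_{D'}\rangle$, and $\log\|p\|_g=\langle D,D'\rangle_g$; see~\cite{MB}. If $D=\ell E+\operatorname{div}f$ over $F_\ell$, then $p=f(D')\langle1_E,1_{D'}\rangle^\ell$. So the character $c$ attached to $p$ is the Kummer character of $f(D')$. Apply Lemma~\ref{kummer} to these bundles and points, and define linear maps
\[ T_\nu(w)=\Bigl(\sum_n\zeta^{-n}w_{\nu,t,n}\Bigr)_t. \]

Let $\ell$ be large and good. Reduce $\Z[\zeta]$ to $\F_\ell$ by $\zeta\mapsto\eps(\sigma)$. The field $F_\ell$ is $\sigma$-stable. For $h\in G_{F_\ell}$, the prime $\ell$ remains good for $\sigma h$, and we can use the same functions $f$, defined over $F_\ell\cap K_m$. The identity
\[ (\sigma h)^m=\sigma^m(\sigma^{1-m}h\sigma^{m-1})\cdots(\sigma^{-1}h\sigma)h \]
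gives
\begin{equation}\label{shift}
\kappa_\nu(\sigma h)=\kappa_\nu(\sigma)+T_\nu(c(h)).
\end{equation}

Suppose that the conclusion fails. By Lemma~\ref{kummer}(2), there are $w_0,\dots,w_s\in W\otimes\CC$ and a linear map $P\colon\CC^{\mathcal T}\to\CC^{s+1}$ such that
\begin{equation}\label{system}
PT_0w_k=\mathbf e_k,\qquad PT_\nu w_k=0\quad(\nu\ge1),
\end{equation}
where the $\mathbf e_k$ are the standard basis. This polynomial system over $\Z[\zeta]$ depends only on the fixed data. Being solvable over $\CC$, it is solvable over $\overline\F_\ell$ for all large $\ell$.

Consider vectors $v_\nu(w)=v_\nu(0)+T_\nu w$ for $w\in W\otimes\overline\F_\ell$, with arbitrary initial values $v_\nu(0)$. Let $\rho$ be the maximal rank of $(v_1,\dots,v_s)$. If all minors of size $\rho+1$ of $(v_0,\dots,v_s)$ vanished identically, then $v_0$ would lie in the span of the others on a dense open set. Take $w$ in this set and move it by $\sum a_kw_k$. By~\eqref{system}, the vector $Pv_0(w)+a$ would lie in the span of $Pv_1(w),\dots,Pv_s(w)$ for general $a\in\overline\F_\ell^{\,s+1}$. This is impossible.

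Hence some such minor is a nonzero polynomial of degree at most $s+1$. It vanishes whenever $v_0$ lies in the span of the others. By~\eqref{shift} and Lemma~\ref{kummer}(1), the hypothesis at $\ell$ holds on a proportion at most $(s+1)/\ell$ of $\sigma G_{F_\ell}$. The event that $\ell$ is good has measure $O(1/\ell)$. So the hypothesis holds almost surely for only finitely many good primes, a contradiction.
\end{proof}

\section{Covers of compact Riemann surfaces}\label{sec-riemann}

Let $M$ be a compact Riemann surface of genus at least two. Put $H=H_1(M,\Z)$, and let $\widehat H$ be its group of unitary characters. Fix $x,x'\in M$ and lifts $\tilde x,\tilde x'$ to the maximal abelian cover, equal if $x=x'$. Fix a local coordinate $t$ at $x$.

For $1\ne\chi\in\widehat H$, there is a unique function $u_\chi$ on this cover such that $u_\chi(hz)=\chi(h)u_\chi(z)$, the function is harmonic off the fibre of $x$, and $u_\chi-\log|t|$ is harmonic at $\tilde x$. Let $R(\chi)=u_\chi(\tilde x')$ if $x\neq x'$. If $x=x'$, let $R(\chi)$ be the value of $u_\chi-\log|t|$ at $\tilde x$.

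\begin{lemma}\label{pole}
The function $R$ is real analytic on $\widehat H\smallsetminus\{1\}$. For $\chi=\exp(2\pi i\int\omega)$ with $\omega$ a small harmonic form, we have $R=U/\lambda$. Here $U$ and $\lambda$ are analytic, $U(0)\ne0$, and $\lambda(\omega)=\|\omega\|^2+O(\|\omega\|^3)$.
\end{lemma}

\begin{proof}
Dividing by $\exp(2\pi i\int_{\tilde x}\omega)$ turns the twisted Laplacian into the analytic family of operators $\Delta_\omega=(d+2\pi i\omega)^*(d+2\pi i\omega)$ on $M$. These are invertible for $\chi\ne1$. Subtract from $u_\chi$ a cutoff of $\log|t|$ and its twisted translates. The remainder becomes $\Delta_\omega^{-1}f_\omega$, where $f_\omega$ is smooth, depends analytically on $\omega$, and satisfies $\int f_0\ne0$. This proves existence, uniqueness, and analyticity.

Near $\omega=0$, the lowest eigenvalue $\lambda_0(\omega)$ is simple. It is analytic, as is its projector $P_\omega$, and $\Delta_\omega^{-1}-P_\omega/\lambda_0(\omega)$ is analytic. We have $P_0f_0\neq0$. Since $d^*\omega=0$, second order perturbation theory gives
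\[ \lambda_0(\omega)=4\pi^2\|\omega\|^2/\mathrm{vol}(M)+O(\|\omega\|^3), \]
the expansion used by Phillips and Sarnak~\cite{PS}.
\end{proof}

Let $Q$ be a finite quotient of $H$. On the corresponding cover, put $x_a=a\tilde x$ and $x'_a=a\tilde x'$ for $a\in Q$. The harmonic function attached to $x_a-x_b$ is $|Q|^{-1}\sum_{\chi\ne1}(\bar\chi(a)-\bar\chi(b))u_\chi$. Thus, for distinct $a,b,c,d\in Q$,
\begin{equation}\label{fourier}
\langle x_a-x_b,x'_c-x'_d\rangle=\frac1{|Q|}\sum_{1\ne\chi\in\widehat Q}(\bar\chi(a)-\bar\chi(b))(\chi(c)-\chi(d))R(\chi).
\end{equation}

\begin{lemma}\label{inversion}
Assume $|Q|\ge4$. Suppose that the right side of~\eqref{fourier}, with a function $\Psi$ in place of $R$, vanishes for all distinct $a,b,c,d$. Then $\Psi$ is constant on $\widehat Q\smallsetminus\{1\}$.
\end{lemma}

\begin{proof}
Put $F(q)=\sum_{\chi\ne1}\chi(q)\Psi(\chi)$. The difference $F(c-a)-F(c-b)$ is independent of $c\notin\{a,b\}$, so it is a function of $a-b$. This function is additive, and hence zero because $Q$ is finite. Thus $F$ is constant on $Q\smallsetminus\{0\}$. Now apply Fourier inversion.
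\end{proof}

Our second fact compares distances on a cover with distances on its Jacobian. Fix $y\in M$ and a finite symmetric generating set of $\pi_1(M,y)$ containing the standard generators. Call a finite unramified Galois cover \emph{thick} if the balls in its Cayley graph satisfy $|B(r)|\ge r^3/256$ for all $r$ between $1$ and the diameter.

Thick covers are cofinal. Indeed, let $M_1$ be any finite Galois cover, and take its mod $\ell$ homology cover. The group of this cover over $M$ surjects onto $(\Z/\ell)^4$, so $|B(r)|\ge\min(r,\ell)^4/256$. Its diameter is $O_{M_1}(\ell)$, so it is thick for large $\ell$.

\begin{proposition}\label{proper}
For every $A>0$ there is $B>0$ with the following property. Let $M'\to M$ be thick, and let $y_1,y_2$ lie over $y$. If $[y_1-y_2]$ has Hodge distance at most $A$ from zero in $J_{M'}$, then $y_1$ and $y_2$ have hyperbolic distance at most $B$.
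\end{proposition}

\begin{proof}
All constants depend only on $M$, $A$, and the choices made on $M$. Let $\Gamma$ be the group of the cover. For $\phi\colon\Gamma\to\CC$, let $\bar\phi$ be its mean, and put $E=\sum_{q,s}|\phi(qs)-\phi(q)|^2$, with $s$ running over the generators. Following~\cite{CS}, let $S_r\phi(q)$ be the average of $\phi$ on $qB(r)$. Then
\[ \|\phi-S_r\phi\|_2\le r\sqrt E,\qquad \|S_r\phi\|_\infty\le|B(r)|^{-1/2}\|\phi\|_2. \]
Telescope the sequence $S_r\phi,\ S_rS_{2r}\phi,\ S_rS_{2r}S_{4r}\phi,\dots$, which equals $\bar\phi$ once a radius reaches the diameter. Thickness gives $\|S_r\phi-\bar\phi\|_\infty=O(\sqrt{E/r})$. We draw two conclusions:
\begin{enumerate}[(a)]
\item $\|\phi-\bar\phi\|_\infty=O(\sqrt E)$;
\item the number of $q$ with $|\phi(q)-\bar\phi|\ge1/4$ is bounded in terms of $E$.
\end{enumerate}

Assume $y_1\neq y_2$, and let $u$ be the harmonic function attached to $y_1-y_2$. Write $u=u_0+v$, where $u_0$ consists of two cutoff logarithms in discs of fixed size. Then $\Delta v=f_{q_1}-f_{q_2}$, where the $f_q$ are the translates of a fixed smooth function. Put $\phi(q)=\int vf_q$. The local Poincar\'e inequality gives $E=O(\|dv\|^2)$. By (a),
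\[ \|dv\|^2=|\phi(q_1)-\phi(q_2)|=O(\|dv\|). \]
So $du$ has bounded $L^2$-norm outside the two discs.

The periods of $*du/2\pi$ modulo $\Z$ represent $\pm[y_1-y_2]$ in $H^1(M',\R/\Z)$. Hence there is a harmonic form $\omega$ with $\|\omega\|\le A$ such that $*du/2\pi-\omega$ has integral periods. Integration gives a map $F$ from $M'\smallsetminus\{y_1,y_2\}$ to the unit circle, with winding numbers $\pm1$ at the two points.

Tile $M'$ by copies of a fundamental polygon of $M$. By the mean value inequality for harmonic forms, the squares of the oscillations of $F$ on the tiles have bounded sum. The boundedly many tiles near $y_1$ and $y_2$ do no harm, since $|F|=1$. Apply (b) to the values of $F$ on a fibre other than that of $y$. We find a union $\Omega$ of boundedly many closed tiles, containing $y_1$ and $y_2$, outside which $F$ stays within $1/2$ of a constant. There $F$ has a continuous argument. By Stokes' theorem, the winding numbers in each component of $\Omega$ sum to zero. So $y_1$ and $y_2$ lie in the same component, whose diameter is bounded.
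\end{proof}

\section{Algebraicity on the Jacobians of covers}\label{sec-jac}

Fix $\sigma$ satisfying Theorem~\ref{known1} and Propositions~\ref{modl}, \ref{indep}, and~\ref{transfer}. In this section, $X$ and $Y$ are affine hyperbolic curves over $K$, and $\alpha\colon\Pi_X\to\Pi_Y$ is a surjection over $G_K$. A connected finite \'etale cover $Y'$ of $Y_{\Qb}$ determines, through $\alpha^{-1}$, a cover $X'$ of the same degree. We denote smooth compactifications by bars, and their Jacobians by $J_{X'}$ and $J_{Y'}$.

\begin{theorem}\label{algebraic}
After conjugating $\alpha$ by an element of $\Pi_Y$, there is an integer $d>0$ with the following property. For every $Y'$, the map $\alpha$ induces a homomorphism $TJ_{X'}\to TJ_{Y'}$ that comes from a homomorphism $\theta\colon J_{X'}\to J_{Y'}$ with $\theta\theta^\vee=d$.
\end{theorem}

The last equation means that $\|\theta^*\omega\|^2=d\|\omega\|^2$ for harmonic forms $\omega$, at one complex place or equivalently at all of them. We begin with a version of Nakamura's characterization of inertia.

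\begin{lemma}\label{inertia}
Let $I\subset D\subset\Pi_X$ be the inertia and decomposition groups of a cusp. If $\alpha(I)\ne1$, then $\alpha(I)$ lies in a unique cuspidal inertia group of $\Pi_Y$, and $\alpha(D)$ lies in the corresponding decomposition group. This case occurs for at least one cusp.
\end{lemma}

\begin{proof}
By Theorem~\ref{known1}(2) and the Weil pairing, $\eps(\sigma^n)$ is never an eigenvalue of $\sigma^n$ on the Tate module of a Jacobian over $K_n$, for $n\geq1$. Since $D$ acts on $I$ through $\eps$, the group $\alpha(I)\cap\Delta_{Y'}$ has trivial image in $TJ_{Y'}$ for every $Y'$.

Let $P$ be a nontrivial pro-$\ell$ Sylow subgroup of $\alpha(I)$, and let $N$ be open and normal in $\Delta_Y$, with $P\not\subset N$. The quotient of order $\ell$ of the cyclic group $NP/N$ is nontrivial on $P$, so it is ramified at a cusp. Hence $P\subset I'N$ for some inertia group $I'$. By compactness, $P$ lies in an inertia group. Distinct inertia groups meet trivially, so the normalizer of $P$ lies in the corresponding decomposition group. This normalizer contains $\alpha(D)$.

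Finally, suppose that $\alpha$ kills all inertia. Then $H_1(Y',\Q_\ell)$ is a quotient of $V_\ell J_{X'}$. If $Y'$ has at least two cusps, this contradicts the first sentence of the proof.
\end{proof}

Call a cusp of $X'$ \emph{essential} if its inertia is not killed by $\alpha$. It then has an \emph{image}, which is a cusp of $Y'$. The lemma also shows that $\alpha$ induces surjections $\Delta_{\overline X'}\to\Delta_{\overline Y'}$ and $TJ_{X'}\to TJ_{Y'}$.

\subsection*{Choice of abelian covers}
Take covers $Y_1\leftarrow Y_2\leftarrow\cdots$ given by a cofinal chain of characteristic open subgroups of $\Delta_Y$, with $\overline Y_1$ of genus at least two. A lift of $\sigma$ to $\Pi_X$ and its image in $\Pi_Y$ give models of the towers $(X_i)$ and $(Y_i)$ over $K$. The maps $\alpha\colon TJ_{X_i}\to TJ_{Y_i}$ commute with $\sigma$. Put $N_i=i!\deg(Y_i/Y)$, and let $y_i$ be the image of an essential cusp of $X_i$.

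Suppose that the cusps of $X_i$ and $Y_i$ are $K_m$-rational, and let $Q$ be a finite quotient of $TJ_{Y_i}/(\sigma^m-1)$. Let $Y_i(Q)$ be the \'etale $Q$-cover of $\overline Y_i$ over $K_m$ that is split over $y_i$. Through $\alpha$ it gives a geometrically connected \'etale $Q$-cover $X_i(Q)$ of $\overline X_i$. By Lemma~\ref{inertia}, this cover is split over each essential cusp with image $y_i$.

By Lemma~\ref{regular}(1), we can choose even integers $m_i$, divisible by $i!$ and by $m_{i-1}$, such that the cusps and $J_{Y_i}[N_i]$ are $K_{m_i}$-rational and $X_i(J_{Y_i}[N_i])$ has $m_i$-regular Jacobian. For primes $\ell_1<\ell_2<\cdots$ with $\ell_j>N_j$, put
\[ Q_{i,j}=J_{Y_i}[N_i]\times\prod_{i\le k\le j}J_{Y_i}[\ell_k]/(\sigma^{m_i}-1),\qquad Q_i=\varprojlim_jQ_{i,j}. \]
Let $\pi_i\colon TJ_{Y_i}\to Q_i$ be the natural surjection. Consider the following condition on $g\in G$:
\begin{itemize}
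\item[$(*)$] for every $i$ and every nonzero tuple $(\gamma_n)_{0\le n<m_i}$ in $H_g(J_{Y_i})$, the element $\pi_i(\sum_n\sigma^{-n}\gamma_n)$ has infinitely many nonzero coordinates.
\end{itemize}

\begin{lemma}\label{primes}
The primes can be chosen so that every $X_i(Q_{i,j})$ has $m_i$-regular Jacobian, and $(*)$ holds on a dense $G_\delta$ subset of $G$ containing $\mathcal D$.
\end{lemma}

\begin{proof}
List the triples $(i,g,(\gamma_n))$ with $g\in\mathcal D$, each infinitely often, so that the $j$-th triple has $i\le j$. Proposition~\ref{indep} gives infinitely many candidates for $\ell_j$ at which the $j$-th triple has a nonzero coordinate. By Proposition~\ref{modl}, all but finitely many of them make $\Phi_{m_i}$ invertible on the $\ell_j$-torsion of the Jacobian of $X_i(Q_{i,j-1})$, for all $i\le j$. Choose one and apply Lemma~\ref{regular}(2). The nonvanishing of a given coordinate is an open condition on $g$, so $(*)$ defines a $G_\delta$ set.
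\end{proof}

\subsection*{Comparison of lattices}
Fix $i$, and write $m,Q,\pi,J,J'$ for $m_i,Q_i,\pi_i,J_{X_i},J_{Y_i}$. Put
\[ \Lambda_g=\pi\alpha(H_g(J)),\qquad \Lambda'_g=\pi(H_g(J')). \]
These are finitely generated dense subgroups of the infinite group $Q$.

\begin{lemma}\label{meagre}
The following subsets of $G$ are meagre:
\begin{enumerate}[\rm(1)]
\item the set of $g$ for which $\Lambda'_g$ is commensurable with a given finitely generated subgroup of $Q$;
\item the set of $g$ for which $\pi\sigma^n\alpha=\pi\vartheta$ for some integer $n$ and some homomorphism $\vartheta\colon H_g(J)\to H_g(J')$ not coming from $\Hom_{\Qb}(J,J')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conjugates $gJ$ and $gJ'$ are locally constant in $g$, and their integral homology groups are countable. So each set is covered by countably many closed sets, each defined by one equation. If the set is not meagre, one of these contains a coset $gG_L$, where $L$ is a number field and $g$ satisfies $(*)$.

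In case (1), we obtain $0\ne\gamma\in H_g(J')$ with $\pi(h^{-1}\gamma)=\pi(\gamma)$ for all $h\in G_L$. For large $\ell$, some such $h$ acts on $J'[\ell]$ by a scalar other than $1$. So almost all coordinates of $\pi(\gamma)$ vanish, contrary to $(*)$.

In case (2), we obtain a non-algebraic $\vartheta$, extended to Tate modules, with $\pi(h^{-1}\vartheta h-\vartheta)=0$ for all $h\in G_L$. Enlarge $L$ so that all endomorphisms of $J\times J'$ are defined over it. Let $\mathfrak a$ be the kernel of
\[ \End(J')\to\Hom(H_g(J),H_g(J'))/\Hom(J,J'),\qquad a\mapsto a\vartheta. \]
The target is torsion-free, so $\mathfrak a\otimes\Q$ is a proper left ideal of a semisimple algebra. It therefore kills some nonzero $\gamma\in H_g(J')$.

Let $U\subset J'[\ell]$ be the sum of the images of the maps $h^{-1}\vartheta h-\vartheta$. It is $G_L$-stable. For large $\ell$, Theorem~\ref{known2}(1) gives $U=\ker a$ with $a\in\End(J')\otimes\F_\ell$. Then $a\vartheta$ is $G_L$-equivariant, so it lies in $\Hom(J,J')\otimes\F_\ell$. For large $\ell$ this forces $a\in\mathfrak a\otimes\F_\ell$, and hence $\gamma\in U$. Again almost all coordinates of $\pi(\gamma)$ vanish, contrary to $(*)$.
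\end{proof}

\begin{proposition}\label{level}
There are $n\in\Z$, $d>0$, and $\theta\in\Hom_{\Qb}(J,J')$ such that $\pi\sigma^n\alpha=\pi\theta$ and $\theta\theta^\vee=d$.
\end{proposition}

\begin{proof}
Call $g$ \emph{matched} if there are $n\in\Z$, $d>0$, and $\vartheta\colon H_g(J)\to H_g(J')$ with $\pi\sigma^n\alpha=\pi\vartheta$ and $\|\vartheta^*\omega\|^2=d\|\omega\|^2$ for all $\omega$. By Lemma~\ref{meagre}(2), it is enough to show that the unmatched elements form a meagre set. Suppose that they do not.

\emph{Step 1: choice of places.} Let $x_1,\dots,x_s$ be the essential cusps of $X_i$ with image $y=y_i$. By Lemma~\ref{meagre}(1), there is an infinite set of unmatched $g$ satisfying $(*)$ such that the groups $\sigma^{-n}\Lambda'_g$, for $0\le n<m$, are pairwise incommensurable. Each $\Lambda_g$ is commensurable with at most one of these groups. An infinite directed graph of out-degree at most one has arbitrarily large independent sets. So we can choose $g_0,\dots,g_s$ in our set such that $\Lambda_{g_k}$ is not commensurable with any $\sigma^{-n}\Lambda'_{g_l}$ for $l\ne k$.

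\emph{Step 2: a relation among Kummer symbols.} Fix a large $j$. Label the fibre of $Y_i(Q_{i,j})$ over $y$ equivariantly as $(y_a)_{a\in Q_{i,j}}$, compatibly in $j$. Let $x_{\nu,a}$ be the point of $X_i(Q_{i,j})$ over $x_\nu$ with image $y_a$. Identify inertia groups with $\Zh(1)$. Then $\alpha$ acts on the inertia at $x_{\nu,a}$ by a scalar $e_\nu\in\Zh$. It is independent of $a$, because these cusps are conjugate under $\Delta_X$.

Let $\ell$ be good for both curves, and let $a,b,c,d\in Q_{i,j}$ be distinct. The function $f$ attached to $y_a-y_b$ defines a Kummer character, with values in $\mu_\ell$, of the fundamental group over $K_m$ of the curve with its cusps removed. Its residues are $1$ at $y_a$, $-1$ at $y_b$, and zero elsewhere. Its pullback by $\alpha$ has the same residues as the sum over $\nu$ of $e_\nu$ times the character attached to $x_{\nu,a}-x_{\nu,b}$. Since $\ell$ is good, an everywhere unramified character factors through $G_{K_m}$. Evaluate at lifts of $\sigma^m$ in the decomposition groups of $x_{1,c}$ and $x_{1,d}$, and subtract. We get
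\[ \kappa_\ell(y_a-y_b,y_c-y_d)=\sum_{\nu=1}^se_\nu\,\kappa_\ell(x_{\nu,a}-x_{\nu,b},\,x_{1,c}-x_{1,d}). \]
Both Jacobians are $m$-regular, since one Tate module is a quotient of the other. Thus Proposition~\ref{transfer} applies, with $\mathcal T$ the set of quadruples $(a,b,c,d)$.

\emph{Step 3: a relation among Green's functions.} For $1\ne\chi\in\widehat Q$, let $R^0_g(\chi)$ be the function $R$ of Section~\ref{sec-riemann} for $g\overline Y_i$ and the pair $(gy,gy)$, evaluated at $\chi\pi|_{H_g(J')}$. For $\nu\ge1$, let $R_g^\nu(\chi)$ be the function $R$ for $g\overline X_i$ and $(gx_\nu,gx_1)$, evaluated at $\chi\pi\alpha|_{H_g(J)}$ and multiplied by $\chi(p_{\nu,g})$. The element $p_{\nu,g}\in Q$ accounts for the translation between our labelling of the fibres and the topological one.

By~\eqref{fourier} and Lemma~\ref{inversion}, Proposition~\ref{transfer} gives a relation
\begin{equation}\label{relation}
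\sum_{\nu=0}^s\sum_{k=0}^s c_{\nu k}\sum_{n=0}^{m-1}\zeta^{-n}R^\nu_{g_k\sigma^n}(\chi)=c
\end{equation}
on $\widehat Q_{i,j}\smallsetminus\{1\}$, with some $c_{0k}\ne0$. The spaces of all relations of this shape decrease with $j$, so they stabilize. Hence one such relation, with some $c_{0k}\ne0$, holds on $\widehat Q\smallsetminus\{1\}$. Put $g=g_k$ for this $k$.

\emph{Step 4: comparison of poles.} Let $\Lambda\subset Q$ be the finitely generated group spanned by the $\sigma^{-n}\Lambda_{g_l}$, the $\sigma^{-n}\Lambda'_{g_l}$, and the $p_{\nu,g_l\sigma^n}$. The image of $\widehat Q$ is dense in the compact Lie group $\widehat\Lambda$. By Lemma~\ref{pole}, each term of~\eqref{relation} extends to $\widehat\Lambda$, locally as a quotient of analytic functions, and the relation persists.

Let $z\in\widehat\Lambda$ be trivial on $\Lambda'_g$. The denominator of a term vanishes at $z$ only if $z$ is trivial on the subgroup of $\Lambda$ belonging to that term. Its leading form is then the pullback of the squared Hodge norm to $\Hom(\Lambda,\R)$. This is a nonzero quadratic form whose kernel is the annihilator of that subgroup.

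For the term $R_g^0$, the numerator is nonzero at $z$. The quadratic form has rank at least four by $(*)$, so it is irreducible over $\CC$. Clear denominators in~\eqref{relation} and compare leading forms. We find that this quadratic form divides the product of the other ones. Hence some other term has a denominator vanishing at $z$, with a proportional quadratic form.

The subgroup belonging to that term is commensurable with $\Lambda'_g$. By Step~1 it is $\sigma^{-n}\Lambda_g$, with $n$ independent of $z$. So every character of $\Lambda$ that is trivial on $\Lambda'_g$ is trivial on $\sigma^{-n}\Lambda_g$. This means that $\sigma^{-n}\Lambda_g\subset\Lambda'_g$. As $\pi$ is injective on $H_g(J')$, there is a homomorphism $\vartheta$ with $\pi\sigma^{-n}\alpha=\pi\vartheta$. The proportionality of the forms says that $\|\vartheta^*\omega\|^2=d\|\omega\|^2$ for some $d>0$. Thus $g$ is matched, a contradiction.
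\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{algebraic}}]
Take $n_i,d_i,\theta_i$ from Proposition~\ref{level} for every $i$. For $i<k$, let $p$ denote the pushforward from level $k$ to level $i$ on either side. For $j\geq k$, the maps $\sigma^{-n_k}p\theta_k$ and $\sigma^{-n_i}\theta_ip$ both agree with $\alpha p$ in $J_{Y_i}[\ell_j]/(\sigma^{m_i}-1)$. Since $\theta_ip\ne0$, condition $(*)$ for $g=1$ gives
\[ n_k\equiv n_i\pmod{m_i},\qquad p\theta_k=\theta_ip. \]
Thus the $n_i$ converge to some $n\in\Zh$. Pulling back forms along the two covers multiplies squared norms by the same degree, so $d_k=d_i=:d$.

The first factor of $Q_k$ gives $(\sigma^{n_k}\alpha-\theta_i)p\equiv0\pmod{N_k}$. The image of $p$ contains $\deg(Y_k/Y)\,TJ_{X_i}$, so $\sigma^{n_k}\alpha\equiv\theta_i\pmod{k!}$. Letting $k\to\infty$, we obtain $\sigma^n\alpha=\theta_i$ for all $i$. Conjugate $\alpha$ by the chosen lift of $\sigma^n$.

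An arbitrary $Y'$ is dominated by some $Y_i$. On $TJ_{X'}$ we have $\deg(Y_i/Y')\,\alpha=p\theta_ip^*$. So $\alpha$ is itself induced by a homomorphism of Jacobians, and pulling back forms to level $i$ gives the same constant $d$.
\end{proof}

\section{Proof of Theorem~\ref{intro-main}}\label{sec-proof}

\begin{theorem}\label{main}
Let $\sigma$ be as in Section~\ref{sec-jac}. For a smooth geometrically connected variety $X$ and an affine hyperbolic curve $Y$ over $K$, the map
\[ \Hom^{\rm dom}_K(X,Y)\to\Hom^{\rm open}_{G_K}(\Pi_X,\Pi_Y)/\Inn(\Pi_Y) \]
is bijective.
\end{theorem}

\begin{proof}
Let $\alpha$ be an open homomorphism over $G_K$. Replacing $Y$ by a finite \'etale cover, we may assume that $\alpha$ is surjective. Assume first that $X$ is an affine hyperbolic curve, and normalize $\alpha$ as in Theorem~\ref{algebraic}.

\emph{Step 1: cusps.} Let $x,x'$ be essential cusps of some $X'$, with images $y,y'$. Choose models of $X'$ and $Y'$ over some $K_m$, corresponding under $\alpha$, over which these cusps are rational. The map $\theta$ commutes with $\sigma^m$ on Tate modules, so it is defined over $K_m$. The Kummer class of $[x'-x]$ in $H^1(K_m,TJ_{X'})$ is the difference of the sections at $x'$ and $x$. By Lemma~\ref{inertia}, $\alpha$ carries it to the Kummer class of $[y'-y]$. The Kummer map is injective by Theorem~\ref{known1}(4). Therefore
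\begin{equation}\label{cusps}
\theta([x'-x])=[y'-y].
\end{equation}

\emph{Step 2: topological fundamental groups.} Fix $i$, and let $\bar\alpha\colon\Delta_{\overline X_i}\to\Delta_{\overline Y_i}$ be induced by $\alpha$. Use a compatible system of essential cusps $x$ in all covers, and their images $y$, as base points. Let $F$ be a number field over which the two pointed curves are defined.

Fix $g\in G_F$ and an element $\gamma\in\Delta_{\overline X_i}$ coming from a loop on $(g\overline X_i)(\CC)$. Let $\overline Y'\to\overline Y_i$ be an \'etale Galois cover that is thick at $g$. Then $\overline X'\to\overline X_i$ is \'etale, and $x$ is joined to $\gamma x$ by a lift of the fixed loop. By the mean value inequality, the integral along this lift of a harmonic form of norm one is bounded independently of the cover. So $[\gamma x-x]$ has bounded Hodge distance from zero. By~\eqref{cusps} and $\theta\theta^\vee=d$, the same holds for $[\bar\alpha(\gamma)y-y]$.

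Proposition~\ref{proper} now bounds the word length of $\bar\alpha(\gamma)$ in the groups of all thick covers. These are cofinal, so $\bar\alpha(\gamma)$ comes from a loop on $(g\overline Y_i)(\CC)$.

\emph{Step 3: the morphism.} By Step~2, each $g\bar\alpha g^{-1}$ with $g\in G_F$ is the completion of a homomorphism between two fixed finitely generated groups. The $G_F$-orbit of $\bar\alpha$ is therefore countable. A countable orbit of a compact group is finite, so $\bar\alpha$ is equivariant for an open subgroup of $G_F$. It extends to the arithmetic fundamental groups over a number field, which are split by the base points. By Theorem~\ref{moch}, its outer class comes from a unique morphism $f_i\colon\overline X_i\to\overline Y_i$ over $\Qb$.

By uniqueness, the $f_i$ are compatible with each other and equivariant for the deck groups, identified by $\alpha$. They descend to one nonconstant morphism $f\colon\overline X\to\overline Y$ over $\Qb$. Suppose that a point of $X$ maps to a cusp, with ramification index $e$. Since $X_i\to X$ is \'etale, the ramification index of every $\overline Y_i\to\overline Y$ at that cusp divides $e$. This is impossible, so $f(X)\subset Y$. The equivariant lifts $f_i$ show that $f_*=\alpha|_{\Delta_X}$ as outer homomorphisms.

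\emph{Step 4: general $X$ and descent.} For general $X$, the Lefschetz theorem gives an affine hyperbolic curve $C\subset X$ over $K$ such that $\Delta_C\to\Delta_X$ is surjective. After conjugating $\alpha$, its pullback to $\Delta_C$ comes from a morphism $C\to Y$ over a number field $F$. The resulting map $\Pi_{C/F}\to\Pi_{Y/F}$ factors through $\Pi_{X/F}$. By Theorem~\ref{moch}, $\alpha|_{\Delta_X}$ comes from a dominant morphism $f$ over $\Qb$.

The outer class of $\alpha|_{\Delta_X}$ is $G_K$-invariant, so $f$ is defined over $K$. We may arrange that $\alpha$ and $f_*$ agree on $\Delta_X$. For $t\in\Pi_X$, the element $\alpha(t)^{-1}f_*(t)$ of $\Delta_Y$ centralizes the open subgroup $\alpha(\Delta_X)$. Hence $\alpha=f_*$, and surjectivity is proved.

\emph{Step 5: injectivity.} Suppose that $f_*=\sigma^n\circ f'_*$ as outer homomorphisms on $\Delta_X$, with $n\in\Zh$. Choose a cusp of $C$ mapped by $f$ to a cusp of $Y$. Comparing the maps on its inertia gives $e=\eps(\sigma^n)e'$ for positive integers $e,e'$. Since $\Q_{>0}\cap\Zh^\times=\{1\}$, we get $\eps(\sigma^n)=1$, and so $n=0$. Thus $f=f'$.
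\end{proof}

\begin{corollary}\label{several}
Let $e\ge2$. For almost all $\sigma\in G^e$, with $K=\Qb(\sigma)$ and $X,Y$ over $K$ as in Theorem~\ref{main}, the map
\[ \Hom_K^{\rm dom}(X,Y)\to\Hom^{\rm open}_{G_K}(\Pi_X,\Pi_Y)/\Inn(\Delta_Y) \]
is bijective.
\end{corollary}

\begin{proof}
Injectivity is one of the standard facts in Section~\ref{sec-known}. Given $\alpha$, apply Theorem~\ref{main} over $\Qb(\sigma_1)$ and over $\Qb(\sigma_2)$. As outer homomorphisms,
\[ \alpha|_{\Delta_X}=\sigma_1^{n_1}\circ f_{1*}=\sigma_2^{n_2}\circ f_{2*}. \]
The argument of Step~5 gives $\eps(\sigma_1^{n_1})=\eps(\sigma_2^{n_2})$.

Fix $N\geq1$. For $\ell\equiv1\pmod N$, consider the event that $\eps(\sigma_1)$ generates $\F_\ell^\times/\F_\ell^{\times N}$ and $\eps(\sigma_2)$ is trivial in it. These events are independent and have the same positive probability, so one of them occurs almost surely. Hence $N$ divides $n_1$ for every $N$, and $n_1=0$. The descent in Step~4 shows that $f_1$ is defined over $K$ and induces $\alpha$.
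\end{proof}

\end{document}
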